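\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\HH}{\mathbf H}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{\mathsf d}
\newcommand{\ee}{\mathbf e}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

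\title{Generic global well-posedness of the ideal MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ideal magnetohydrodynamics; Generic well-posedness; Admissible solutions; Alfv\'en waves.}
\subjclass[2020]{35Q35, 76W05, 35A02, 35D30.}

\begin{abstract}
We prove that the three-dimensional ideal incompressible MHD equations are globally well-posed for a residual set of initial data and forces in the energy class $L^2_x\times L^1_tL^2_x$, without any smallness. For such data the admissible weak solution exists, is unique, satisfies the balances of energy and cross helicity, and is the strong limit of the viscous resistive solutions. The main step shows that blow-up can always be prevented by an arbitrarily small change of the forces in $L^1_tL^2_x$. The proof stores the energy lost by an auxiliary dissipative system in Alfv\'en waves on magnetic surfaces, and steers these waves at vanishing cost by means of a geometric phase.
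\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{Generic well-posedness in the energy class}

This paper concerns the equations of ideal magnetohydrodynamics (MHD) on $\T^3=\R^3/\Z^3$,
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\p_tu+u\cdot\nabla u-B\cdot\nabla B+\nabla p=f_u,\\
&\p_tB+u\cdot\nabla B-B\cdot\nabla u=f_B,\\
&\dv u=\dv B=0,
\end{aligned}\right.
\end{equation}
for the velocity $u$ and the magnetic field $B$. In the Els\"asser variables $z^\pm=u\pm B$, $f^\pm=f_u\pm f_B$, they read
\begin{equation}\label{els}
\E^\pm(z):=\p_tz^\pm+\P(z^\mp\cdot\nabla z^\pm)=f^\pm,\qquad z(0)=z_0,
\end{equation}
where $\P$ is the Leray projection. Let $\HH$ be the space of pairs $z=(z^+,z^-)$ of solenoidal $L^2$ fields, of arbitrary mean. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for $L^2$ norms and products. The natural space of data is
\[
\mathcal X=\HH\times L^1(0,\infty;\HH).
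\]
A weak solution $z\in C_w([0,\infty);\HH)$ of \eqref{els} is \emph{admissible} if
\[
\|z(t)\|^2\le\|z_0\|^2+2\int_0^t(f,z)\,ds\qquad\text{for all }t\ge0.
\]

Smooth data give smooth solutions for a short time. Global smooth solutions are known in perturbative regimes, for instance near a strong uniform magnetic field on the whole space \cite{BSS}. Sufficiently regular weak solutions conserve energy \cite{CKS}, but rough ones need not. Convex integration has produced bounded solutions with compact support in space-time \cite{FLS}, and finite energy solutions whose magnetic helicity is not constant \cite{BBV}. Admissible solutions can be non-unique already for $B=0$ \cite{DLS}. So \eqref{els} is not well-posed on all of $\mathcal X$.

One may still ask whether it is well-posed for \emph{most} data. For the two-dimensional Euler equations the answer is positive. Lions \cite[Chapter 4]{Lions} proved this for a residual set of pairs of data and forces, and Galeati \cite{Gal} recently treated residual sets of initial data. Both arguments rest on the global regularity of smooth planar flows. For the three-dimensional Navier--Stokes equations, density results for forces go back to Fursikov \cite{Fur}, in norms weaker than those of the energy class. Ideal MHD has neither a global regularity theorem nor dissipation, and to our knowledge the question has remained open for it.

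Our first result answers it.

\begin{theorem}[Generic global well-posedness]\label{thm-generic}
There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that the following holds for every $(z_0,f)\in\mathcal G$.
\begin{enumerate}
\item[(i)] Problem \eqref{els} has exactly one admissible solution $z$, and $z\in C([0,\infty);\HH)$.
\item[(ii)] Energy and cross helicity are balanced: $\|z^\pm(t)\|^2=\|z_0^\pm\|^2+2\int_0^t(f^\pm,z^\pm)\,ds$ for all $t$.
\item[(iii)] Admissible solutions whose data converge to $(z_0,f)$ in $\mathcal X$ converge to $z$ in $\HH$, locally uniformly in time.
\item[(iv)] Let $(u^{\nu,\mu},B^{\nu,\mu})$ be any Leray--Hopf solutions with data $(z_0,f)$, viscosity $\nu$ and resistivity $\mu$. As $\nu,\mu\to0$ they converge to $z$ in the same sense, and for every $T$
\[
\int_0^T\nu\|\nabla u^{\nu,\mu}\|^2+\mu\|\nabla B^{\nu,\mu}\|^2\,dt\to0 .
\]
\end{enumerate}
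Moreover, for every smooth $z_0\in\HH$ the set $\{f:(z_0,f)\in\mathcal G\}$ is a dense $G_\delta$ in $L^1(0,\infty;\HH)$.
\end{theorem}

\subsection{General result: density of smooth solutions}

Theorem \ref{thm-generic} is deduced from the following substitute for global regularity.

\begin{theorem}[Small forces prevent blow-up]\label{thm-dense}
Let $z_0\in\HH$ be smooth, $f\in L^1(0,T;\HH)$ with $0<T<\infty$, and $\ve>0$. Then there is a smooth solenoidal pair $z$ on $[0,T]\times\T^3$ with
\[
z(0)=z_0,\qquad\int_0^T\|\E(z)-f\|\,dt<\ve .
\]
\end{theorem}

\subsection{Comments on main results}\leavevmode

\medskip\noindent{\bf $\bullet$ The size of the force.}
Preventing blow-up by a force that is small in a negative Sobolev norm is easy, since a weak hyperviscosity does so. A force that is small in $L^1_tL^2_x$ can change the energy and the cross helicity only slightly. The solutions of Theorem \ref{thm-dense} therefore cannot dissipate whatever cascades to small scales. They have to keep it, in a form that stays smooth.

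\medskip\noindent{\bf $\bullet$ Scope.}
Both $f_u$ and $f_B$ are perturbed, and the perturbation is small only in $L^1_tL^2_x$. We make no claim about a given force, such as $f=0$. In particular, Theorem \ref{thm-generic} is compatible with blow-up and with anomalous dissipation for particular forces. The proof uses all three space dimensions.

\subsection{Novelties of the proof}\leavevmode

\medskip\noindent{\bf $\bullet$ Friction with two energy gaps.}
We first solve an auxiliary dissipative system whose energy loss pays for its Reynolds stress. This way of producing subsolutions is used in convex integration for the Euler equations by Cheskidov, Zeng and Zhang \cite{CZZ}; see also Demmel and Wiedemann \cite{DW}. In MHD there are two energies $\|z^\pm\|^2$, both of which must pay, and the field must stay frozen up to an error that is small in $L^2$. We achieve this with a friction, dual to the Lipschitz norm, whose argument is weighted by the two current energy gaps.

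\medskip\noindent{\bf $\bullet$ Steering Alfv\'en waves.}
The stress is realized by a wave of finite amplitude oscillating across magnetic surfaces, in the spirit of geometric optics \cite{LH}. Such a wave is quickly distorted by the flow. We show that it can be replaced by \emph{any} other linearly polarized wave with the same two energy densities, in arbitrarily short time and at arbitrarily small cost. The polarization is turned by parallel transport over a weak, long Alfv\'en wave. This is an analogue of Rytov's law in optics \cite{Ryt}.

\medskip\noindent{\bf $\bullet$ Changing the profile.}
A half-turn of the polarization reflects a group of layers about their mean. Together with permutations of layers, these reflections act with dense orbits on the energy sphere. The idea of steering parallel flows with small $L^1_tL^2_x$ forces, by permuting layers and letting them exchange momentum, is due to Shnirelman \cite{Shn}, for the planar Euler equations.

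\section{The laminate scheme}\label{sec-scheme}

This section states the four propositions from which Theorem \ref{thm-dense} follows. By density we may assume that $f$ is smooth on $\R\times\T^3$ with compact support. It is fixed until the end of Section \ref{sec-dense}. We set $\dv(a\otimes b)=\p_j(a\,b_j)$. For a symmetric matrix $R$, $|R|_*$ is the sum of the absolute values of its eigenvalues.

A \emph{path} is a smooth solenoidal pair $z$ on a compact time interval. Its \emph{cost} is $\int\|\E(z)-f\|\,dt$. Two paths $z_1,z_2$ on adjacent intervals with common endpoint $t_1$ can be glued. Extend them smoothly and interpolate with a monotone cutoff on a very short interval. The extra cost is at most $\|z_1(t_1)-z_2(t_1)\|$ plus an arbitrarily small number. We refer to this as a \emph{jump}.

\subsection{Subsolutions with two energy gaps}

\begin{proposition}[Subsolution]\label{prop-sub}
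Given a smooth $z_0\in\HH$ and $T,\ve>0$, there are a path $\bar z$ on $[0,T]$, a smooth symmetric matrix field $R$, and smooth functions $G^\pm(t)>0$ with the following properties. Put $r^\pm=\E^\pm(\bar z)+\P\dv R-f^\pm$. Then
\begin{gather}
\|\bar z(0)-z_0\|+\big(G^+(0)+G^-(0)\big)^{1/2}+\int_0^T\|r\|\,dt<\ve,\label{sub1}\\
\frac{dG^\pm}{dt}=-2(R,\nabla\bar z^\pm),\qquad\int_{\T^3}|R|_*\,dx<\sqrt{G^+G^-}.\label{sub2}
\end{gather}
Moreover, for every $t$ the zero set of $\bar B(t)=\frac12(\bar z^+-\bar z^-)(t)$ has finite $\mathcal H^1$ measure.
\end{proposition}

\subsection{Laminates}

We write $\av{\cdot}$ for the mean in a fast variable $\vt\in\T$.

\begin{definition}
A \emph{laminate} $\LL=(z,\Phi,\xi^\pm,\alpha^\pm)$ consists of:
\begin{itemize}
\item a smooth \emph{background} $z\in\HH$, with velocity $u$ and magnetic field $B$;
\item a smooth real \emph{phase} $\Phi$ on an open set $O$ on which $B\ne0$, $\nabla\Phi\ne0$ and $B\cdot\nabla\Phi=0$;
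\item smooth unit \emph{polarizations} $\xi^\pm\perp\nabla\Phi$ on $O$;
\item real \emph{profiles} $\alpha^\pm\in C_c^\infty(O\times\T)$ with $\av{\alpha^\pm}=0$.
\end{itemize}
Its \emph{energy densities} are $e^\pm=\av{(\alpha^\pm)^2}$, and its \emph{energies} are $\int e^\pm dx$. For $\lambda>0$ put
\[
\LL_\lambda^\pm(x)=z^\pm(x)+\alpha^\pm(x,\lambda\Phi(x))\,\xi^\pm(x).
\]
For $t\le t'$, let $\dd(t,\LL;t',\LL')$ be the infimum of
\[
\limsup_{\lambda\to\infty}\Big(\|z_\lambda(t)-\LL_\lambda\|+\int_t^{t_\lambda}\|\E(z_\lambda)-f\|\,ds+\|z_\lambda(t_\lambda)-\LL'_\lambda\|\Big)
\]
over all families of paths $z_\lambda$ on intervals $[t,t_\lambda]$ with $t_\lambda\to t'$.
\end{definition}

Gluing, and the continuity of $f$ under time shifts, give the triangle inequality for $\dd$. A diagonal argument shows that
\begin{equation}\label{lsc}
\dd(t,\LL;t,\LL')\le\liminf_{t'\downarrow t}\dd(t,\LL;t',\LL').
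\end{equation}

We call $(\Phi,\xi)$ a \emph{geodesic pair} for $B$ if $\Phi$ is a phase, $\xi$ is a polarization, and $\xi\cdot\nabla\xi$ is parallel to $\nabla\Phi$. If $B(x_0)\ne0$ and $|\xi_0|=1$, there is a geodesic pair near $x_0$ with $\xi(x_0)=\xi_0$. Indeed, take for $\Phi$ a linear combination of two first integrals from the flow box theorem, with $\xi_0\cdot\nabla\Phi(x_0)=0$. Then launch geodesics of its level surfaces from a small surface transversal to $\xi_0$. On a fixed small ball, this pair depends continuously on $B$ in $C^\infty$.

A ball of radius at most $1/10$ is \emph{good} for $B$ if a neighborhood of its closure carries three geodesic pairs whose polarizations are linearly independent at every point. All balls in a small neighborhood of a point where $B\ne0$ are good, both for $B$ and for all nearby fields.

\subsection{Main steering estimates}

\begin{proposition}[Relamination]\label{prop-relam}
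Any two laminates, with backgrounds $z,z'$ and densities $e,e'$, satisfy
\[
\dd(t,\LL;t,\LL')\le\|z-z'\|+2\|\sqrt e-\sqrt{e'}\|.
\]
\end{proposition}

Next, let $\LL$ be a laminate with $\xi^+=\xi^-=\xi$, where $(\Phi,\xi)$ is a geodesic pair. Put $\hat\alpha=\int_0^\vt\alpha$, and at time $t$ define
\begin{align}
\dot z^\pm&=f^\pm(t)-\P\dv\big(z^\pm\otimes z^\mp+\av{\alpha^+\alpha^-}\,\xi\otimes\xi\big),\label{zdot}\\
n^\pm&=(z^\mp+\alpha^\mp\xi)\cdot\nabla_x\alpha^\pm+\alpha^\mp\,\xi\otimes\xi:\nabla z^\pm-\dv_x(\hat\alpha^\mp\xi)\,\p_\vt\alpha^\pm,\label{ndef}\\
\dot\alpha^\pm&=\av{n^\pm}-n^\pm,\qquad e^\pm_\tau=\av{(\alpha^\pm+\tau\dot\alpha^\pm)^2}.\notag
\end{align}
An integration by parts in $\vt$ gives $e_\tau=e+\tau\dot e+O(\tau^2)$, where
\begin{equation}\label{edot}
\dot e^\pm=-\dv\big(e^\pm z^\mp+\av{(\alpha^\pm)^2\alpha^\mp}\,\xi\big)-2\av{\alpha^+\alpha^-}\,\xi\otimes\xi:\nabla z^\pm .
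\end{equation}

\begin{proposition}[Short-time evolution]\label{prop-step}
Suppose in addition that the profiles are supported over a ball of radius $\varrho\le1/10$. Then, for small $\tau>0$ and every laminate $\LL'$,
\[
\dd(t,\LL;t+\tau,\LL')\le\|z+\tau\dot z-z'\|+2\|\sqrt{e_\tau}-\sqrt{e'}\|+\tau\big(C_f\varrho^{3/2}+K\big)+O(\tau^2).
\]
Here $C_f$ depends only on $f$, and $K\le C\|z\|_{C^1}(1+\|\nabla\xi\|_{L^\infty(\supp\alpha)})\|\alpha\|$. If $\alpha^-$ is a nonzero constant multiple of $\alpha^+$, one can take $K=0$. The term $O(\tau^2)$ is uniform in $t$, and for $\LL$ in $C^\infty$-compact families with a common domain $O$ and supports in a common compact set.
\end{proposition}

\begin{proposition}[Transfer]\label{prop-transfer}
Let $\LL,\LL'$ have the same background and the same two energies. Suppose that their profiles are supported over good balls lying in the same component of $\{B\ne0\}$. Then $\dd(t,\LL;t,\LL')=0$.
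\end{proposition}

\section{Approximate MHD equations with friction}

\begin{proof}[Proof of Proposition \ref{prop-sub}]
Fix $\delta>0$ with $\sqrt{8\delta}<\ve/2$, and work on $[0,T+1]$. We write $Dv$ for the symmetric gradient, and a subscript $\ell$ for mollification in space with a nonnegative kernel.

\medskip\noindent{\bf Step 1: the Galerkin system.}
Let $P_n$ be the projection onto solenoidal trigonometric polynomials of degree at most $n$. We solve
\[
\p_tz_n^\pm+P_n(z_n^\mp\cdot\nabla z_n^\pm)=P_n(f^\pm+\dv\Sigma_n),\qquad z_n(0)=P_nz_0,
\]
where
\begin{gather*}
G_n^\pm=4\delta+\|P_nz_0^\pm\|^2-\|z_n^\pm\|^2+2\int_0^t(f^\pm,z_n^\pm)\,ds,\\
v_n=\frac{G_n^-z_n^++G_n^+z_n^-}{G_n^++G_n^-},\qquad
\Sigma_n=\delta\,\frac{|Dv_n|^{2n-2}Dv_n}{\big(1+\|Dv_n\|_{L^{2n}}^{2n}\big)^{1-1/(2n)}} .
\end{gather*}
This is a smooth ODE for $(z_n,G_n^\pm)$ as long as $G_n^\pm>0$. We have $\|\Sigma_n\|_{L^1}\le\delta$ and $(\Sigma_n,Dv_n)\ge\delta(\|Dv_n\|_{L^{2n}}-1)_+$. Since $\dot G_n^\pm=2(\Sigma_n,\nabla z_n^\pm)$,
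\[
\frac d{dt}(G_n^+G_n^-)=2(G_n^++G_n^-)(\Sigma_n,Dv_n)\ge0 .
\]
Thus $G_n^\pm$ stay positive. By their definition and Gronwall's inequality, $\|z_n\|$ and $G_n^\pm$ are bounded independently of $n$. Hence the solution exists on the whole interval, and
\begin{equation}\label{gal}
G_n^+G_n^-\ge16\delta^2,\qquad\int_0^{T+1}\|Dv_n\|_{L^{2n}}\,dt\le C .
\end{equation}

\medskip\noindent{\bf Step 2: the field remains frozen.}
Write $v_n=u_n+\gamma_n(t)B_n$, so that $|\gamma_n|\le1$. Along a subsequence, $z_n\to z$ in $C_w([0,T+1];\HH)$ and $\gamma_n\to\gamma$ weakly-$*$. Therefore $v_n\to v=u+\gamma B$ weakly. By \eqref{gal} and lower semicontinuity, $Dv\in L^1_tL^\infty_x$. By Korn's inequality, $v_n$ is bounded in $L^1_tH^1_x$ and $v\in L^1_tH^1_x$.

We claim that $u_n\times B_n=v_n\times B_n$ converges to $v\times B=u\times B$ in distributions. Indeed, $v_n-P_Mv_n\to0$ in $L^1_tL^2_x$ as $M\to\infty$, uniformly in $n$. For fixed $M$, the product $(P_Mu_n+\gamma_nP_MB_n)\times B_n$ converges, because $P_Mz_n$ converges uniformly and $B_n$ converges in $C_wL^2$. As $\Sigma_n$ cancels in the equation for $B_n$, we obtain $\p_tB=\curl(v\times B)+f_B$.

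We use the commutator lemma of DiPerna and Lions \cite{DL} in the following form. If $\nabla v\in L^1_tL^2_x$, then
\begin{equation}\label{comm}
\curl\big((v\times B)_\ell-v_\ell\times B_\ell\big)\to0\quad\text{in }L^1_tL^q_x,
\end{equation}
with $q=1$ if $B\in L^\infty_tL^2_x$, and with $q=2$ if $B$ is bounded. Let $M(t)$ solve $M'=\|Dv\|_{L^\infty}M+\|f_B\|_{L^\infty}$ with $M(0)=\|B(0)\|_{L^\infty}$. The equation for $B_\ell$ and the case $q=1$ give
\[
\frac d{dt}\int(|B_\ell|-M)_+\,dx\le\|Dv\|_{L^\infty}\int(|B_\ell|-M)_+\,dx+o(1),
\]
where $o(1)\to0$ in $L^1_t$. Hence $|B|\le M$, and \eqref{comm} holds with $q=2$.

\medskip\noindent{\bf Step 3: mollification.}
Let $R_{n}$ be the symmetric part of $(z_n^+\otimes z_n^-)_\ell-z^+_{n,\ell}\otimes z^-_{n,\ell}-\Sigma_{n,\ell}$. Put $d_n^\pm=\|z_n^\pm\|^2-\|z_{n,\ell}^\pm\|^2$. The first two terms of $R_n$ form a covariance, so the Cauchy--Schwarz inequality and \eqref{gal} yield
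\[
\int|R_n|_*\,dx\le\sqrt{d_n^+d_n^-}+2\delta\le\sqrt{(G_n^++d_n^+)(G_n^-+d_n^-)}-2\delta .
\]
For fixed $\ell$, the functions $G_n^\pm+d_n^\pm$ converge uniformly to
\[
\tilde G^\pm=4\delta+\|z_0^\pm\|^2-\|z_\ell^\pm\|^2+2\int_0^t(f^\pm,z^\pm)\,ds .
\]
These functions are continuous, and they are bounded above and away from zero uniformly in $\ell$. Let $\tilde R$ be a weak-$*$ limit of $R_n$. It is bounded in time with values in every $C^k$, and $\int|\tilde R|_*\le(\tilde G^+\tilde G^-)^{1/2}-2\delta$ for a.e.\ $t$. Since $u_\ell\times B_\ell=v_\ell\times B_\ell$,
\[
\E^\pm(z_\ell)+\P\dv\tilde R=f^\pm_\ell\pm\curl\big((v\times B)_\ell-v_\ell\times B_\ell\big).
\]
The right side tends to $f^\pm$ in $L^1_tL^2_x$ as $\ell\to0$.

Take $\ell$ small. Mollify $z_\ell$ and $\tilde R$ in time, using future values, on a much smaller scale. Finally add a small constant vector $b_0$ to the magnetic field, chosen by Sard's theorem so that $0$ is a regular value of the resulting field on space-time. Call the outcome $(\bar z,R)$. The zeros of $\bar B$ form a curve of finite length, which gives the last assertion.

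Define $G^\pm$ by the differential equation in \eqref{sub2} with $G^\pm(0)=4\delta$. The energy identity for $\bar z^\pm$ gives
\[
G^\pm=4\delta+\|\bar z^\pm(0)\|^2-\|\bar z^\pm\|^2+2\int_0^t(f^\pm+r^\pm,\bar z^\pm)\,ds .
\]
So $G^\pm-\tilde G^\pm$ is as small as we please, uniformly in time. This proves \eqref{sub1} and \eqref{sub2}.
\end{proof}

\section{Plane waves}\label{sec-plane}

In this section the force is zero, fields are periodic on $\R^3$ with lattices that may differ, and $\|\cdot\|$ is the root mean square over $\R^3$. The rescaling $z(t,x)\mapsto z(\Lambda t,\Lambda x)$ preserves costs.

\subsection{Two-scale calculus}

Let $\Phi(t,x)$ have nonvanishing gradient. Let $a(t,x,\vt)\perp\nabla\Phi$ have zero mean in $\vt$, and let $\hat a\perp\nabla\Phi$ be a primitive in $\vt$. Profiles are evaluated at $\vt=\lambda\Phi$. The solenoidal field
\[
W[a]=\lambda^{-1}\curl\Big(\hat a\times\frac{\nabla\Phi}{|\nabla\Phi|^2}\Big)
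\]
equals $a+\lambda^{-1}\curl_x(\hat a\times\nabla\Phi/|\nabla\Phi|^2)$, and it satisfies $\lambda W[a]\cdot\nabla\Phi=-\dv_x\hat a$. Therefore, for smooth $z$,
\begin{equation}\label{N}
\begin{gathered}
W[a^\mp]\cdot\nabla(z^\pm+W[a^\pm])=N^\pm+O(\lambda^{-1}),\\
N^\pm:=a^\mp\cdot\nabla_x(z^\pm+a^\pm)-(\dv_x\hat a^\mp)\,\p_\vt a^\pm,\qquad\av{N^\pm}=\dv\av{a^\pm\otimes a^\mp}.
\end{gathered}
\end{equation}
Oscillating normal terms are almost gradients. If $\av\mu=0$, then $\mu\nabla\Phi=\nabla(\lambda^{-1}\hat\mu)+O(\lambda^{-1})$, so
\begin{equation}\label{normal}
\|\P(\mu\nabla\Phi)\|=O(\lambda^{-1}).
\end{equation}

\subsection{Rotation of the polarization}

We work on $(\R/k^{-1}\Z)\times\T^2$, where $k>0$.

\begin{lemma}[Geometric phase]\label{lem-rot}
Let $J\subset\T$ be a finite union of disjoint open intervals and $A\in C_c^\infty(J)$. Let $c^\pm\in C^\infty(\T)$ be locally constant on $J$, with $c^+\ne c^-$ there. Let $\alpha^\pm\in C^\infty(\T)$ have zero mean, and let $\xi_0^\pm,\xi_1^\pm\perp\ee_1$ be unit vectors. Put
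\[
Z_j^\pm=c^\pm(x_2)\,\ee_3+A(x_2)\,\alpha^\pm(\Lambda kx_1)\,\xi_j^\pm,\qquad j=0,1.
\]
Given $\ve>0$, there is $T>2$ such that for all large integers $\Lambda$ there is a path $z$ on $[0,T]$, with the same mean as $Z_0$, satisfying
\[
\|z(0)-Z_0\|+\|z(T)-Z_1\|\le\ve,\qquad\|\E(z)(t)\|\le\ve\,1_{[0,1]\cup[T-1,T]}(t)+\ve/T .
\]
For fixed $J$ and $A$, the time $T$ and the threshold for $\Lambda$ are uniform when the other data range over compact sets on which $|c^+-c^-|$ is bounded below on $J$.
\end{lemma}

\begin{proof}
{\bf Step 1: the long waves.}
Let $\zeta(t)$ vanish near $0$ and $T$ and equal $1$ on $[1,T-1]$, with derivatives bounded independently of $T$. Let $H^\pm,\chi\in C_c^\infty(J)$, where $\chi$ has zero mean and equals $1$ near $\supp A$. Put $\p^\pm=\p_t+c^\pm\p_3$, $\kappa=1/T$, and
\begin{gather*}
h=T^{-1/2}\zeta(t)\sum_\pm H^\pm(x_2)\sin2\pi(x_3-c^\pm t),\qquad\Phi=k(x_1-h),\\
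\bar z^\pm=c^\pm\ee_3+\big(\p^\pm h\pm\kappa k^{-1}\chi(x_2)\big)\ee_1 .
\end{gather*}
Write $D^\pm=\p_t+\bar z^\pm\cdot\nabla$. Then $D^\mp\bar z^\pm=\p^+\p^-h\,\ee_1$. This vanishes for $t\in[1,T-1]$ and is $O(T^{-1/2})$ otherwise. Also $D^\pm\Phi=\pm\kappa$ near $\supp A$.

Let $\nu=\nabla\Phi/|\nabla\Phi|$, and define $\xi^\pm\perp\nu$ by parallel transport:
\[
D^\mp\xi^\pm=-(\xi^\pm\cdot D^\mp\nu)\,\nu,\qquad\xi^\pm(0)=A\xi_0^\pm .
\]
Along a trajectory of $\bar z^-$, the coordinate $x_2$ is constant and $\dot x_3=c^-$. The normal $\nu\parallel(1,-\p_2h,-\p_3h)$ describes a loop on the unit sphere based at $\ee_1$. Parallel transport along this loop is the rotation by the enclosed signed area. For $t\in[1,T-1]$, the point $T^{1/2}(\p_2h,\p_3h)$ runs around a translate of the ellipse $((H^+)'\sin\phi,\,2\pi H^+\cos\phi)$, with $\dot\phi=2\pi(c^--c^+)$. Up to the choice of orientation, the area is therefore
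\[
\int(1+O(T^{-1}))\,\p_2h\;d(\p_3h)=2\pi^2(c^+-c^-)H^+(H^+)'+O(T^{-1}).
\]
Here the error is understood with $O(T^{-1})$ multiplying the absolute value of the integrand. On each component of $J$ we take $(H^+)^2$ positive and affine near $\supp A$, with the slope that makes the main term equal to the angle from $\xi_0^+$ to $\xi_1^+$. We choose $H^-$ for $\xi^-$ in the same way. Then $\xi^\pm(T)=A\xi_1^\pm+O(T^{-1})$. Fix $T$ large.

\medskip\noindent{\bf Step 2: the short waves.}
We use the calculus above with $\lambda=\Lambda$ and a second periodic variable $\varsigma=\Lambda\kappa t$. Put
\[
a^\pm=\xi^\pm\alpha^\pm(\vt\pm\varsigma),\qquad L^\pm=\kappa(\p_\varsigma\mp\p_\vt),
\]
and use primitives with zero mean. Near $\supp A$, the operator $D^\mp$ acts on profiles as its slow part plus $\Lambda L^\pm$, and $L^\pm$ annihilates $a^\pm$ and $\hat a^\pm$. We look for
\[
z^\pm=\bar z^\pm+W[a^\pm]+\Lambda^{-1}m^\pm(t,x,\varsigma)+\Lambda^{-1}W[b^\pm],
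\]
with $m^\pm$ solenoidal and $b^\pm\perp\nabla\Phi$. By \eqref{N}, $\E^\pm(z)-\E^\pm(\bar z)$ is, up to $O(\Lambda^{-1})$, the Leray projection of
\[
(D^\mp\xi^\pm)\,\alpha^\pm+N^\pm+(m^\mp\cdot\nabla\Phi)\,\p_\vt a^\pm+\kappa\p_\varsigma m^\pm+L^\pm b^\pm .
\]
The first term is normal, so it is negligible by \eqref{normal}.

Each term of $N^\pm$ is a function of $\vt\pm\varsigma$ times a function of $\vt\mp\varsigma$ with zero mean. So $N^\pm$ has zero mean along the orbits of $L^\pm$, and $\av{N^\pm}$ has zero mean in $\varsigma$. Let $m^\pm$ be the solution of $\kappa\p_\varsigma m^\pm=-\P\av{N^\pm}$ with zero mean in $\varsigma$. It has zero spatial mean, since $\av{N^\pm}$ is a divergence. Now
\[
S^\pm=N^\pm-\av{N^\pm}+(m^\mp\cdot\nabla\Phi)\,\p_\vt a^\pm
\]
is supported over $\supp A$, and it has zero mean both in $\vt$ and along the orbits of $L^\pm$. By Fourier series we can choose $b^\pm$ with $\av{b^\pm}=0$ such that $-L^\pm b^\pm$ is the tangential part of $S^\pm$. The normal part is negligible by \eqref{normal}.

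Thus $\E(z)=\E(\bar z)+O(\Lambda^{-1})$. At $t=0$ and $t=T$ we have $h=0$ and $\varsigma\in\Z$. Hence $z$ differs from $Z_0$ and $Z_1$ at these times by $O(T^{-1})+O(\Lambda^{-1})$. Every constant above is uniform as stated.
\end{proof}

\subsection{Change of the profile}

We shall perform many steering processes at once, at different points of space. They must incur their costs at the same times, which motivates the next definition.

A \emph{budget} is a finite list of times $T_1,\dots,T_n$, numbers $\delta_0,\dots,\delta_n\ge0$, and integrable functions $\rho_i\ge0$ on $[0,T_i]$. Its \emph{total} is $\sum\delta_i+\sum\int\rho_i$. A \emph{chain} from $Z$ to $Z'$ within this budget is a list of periodic paths $z_i$ on $[0,T_i]$, all with the same mean as $Z$, such that
\[
\|z_1(0)-Z\|\le\delta_0,\quad\|z_{i+1}(0)-z_i(T_i)\|\le\delta_i,\quad\|Z'-z_n(T_n)\|\le\delta_n,\quad\|\E(z_i)(t)\|\le\rho_i(t).
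\]
A family of pairs $(Z,Z')$ is \emph{linked} if, for every $\ve>0$, all its members are joined by chains within one budget of total less than $\ve$.

A \emph{parallel state} is a pair $z^\pm=(\pm b+\alpha^\pm(x_1,x_2))\,\ee_3$, with $b>0$ and $\alpha^\pm$ periodic of zero mean. Smooth parallel states are steady solutions. Hence a finite union of linked families of parallel states is linked: treat the families one after another, while the others rest at smooth approximations of their current states.

\begin{lemma}[Rearrangement]\label{lem-perm}
Consider parallel states that are constant on the cells of a periodic grid of congruent parallelograms, with a fixed number of cells. Apply a fixed permutation to the values of $\alpha^+$, or of $\alpha^-$. When $b$, the lattice and the values range over compact sets, the resulting family of pairs is linked.
\end{lemma}

\begin{proof}
It suffices to exchange two adjacent cells for $\alpha^+$. In affine coordinates their union is $[-1,1]^2$. Take a stream function $F(y_1^{2m}+y_2^{2m})$ supported inside this square. Choose $m$ large and $F$ such that, outside a set of small area, each streamline is traversed halfway in unit time. The time-one map of the resulting field $w$ is $y\mapsto-y$ outside that set, so it exchanges the two cells up to a small error.

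Replace $\alpha^\pm$ by smooth approximations, add $\eta w$ to $z^-$, and let $\alpha^+$ be transported by $\eta w$ for a time $1/\eta$. Since nothing depends on $x_3$, we get $\E^+=\E^-=0$. The two jumps that switch $\eta w$ on and off cost $O(\eta)$.
\end{proof}

\begin{lemma}\label{lem-group}
Let $n\ge4$ and $V=\{a\in\R^n:\sum a_i=0\}$. Let $\iota$ replace $a_i$ by $2\bar a-a_i$ for $i=1,2,3$, where $\bar a=(a_1+a_2+a_3)/3$. Then $\iota$ and the permutations generate a group whose closure contains $SO(V)$.
\end{lemma}

\begin{proof}
This is a case of the theorem of Eaton and Perlman \cite{EP}; here is a proof. The map $\iota\circ(12)$ is the reflection along $(1,1,-2,0,\dots,0)$. Its product with $(34)$ is a plane rotation by an angle with cosine $-1/3$. This angle is not a rational multiple of $\pi$. So the closure contains $SO(E)$ for some subspace $E$ with $\dim E\ge2$; take $E$ maximal. If $E\ne V$, then by irreducibility some transposition $s$ has $sE\ne E$. Then $E\cap sE$ is a hyperplane in $E$, and $SO(E)$ and $SO(sE)$ generate $SO(E+sE)$. This contradicts maximality.
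\end{proof}

A \emph{plane wave} over $B_0\ne0$ is a pair $\pm B_0+\alpha^\pm(\mathbf k\cdot x)\,\xi^\pm$. Here $\mathbf k\perp B_0$ is nonzero, $\xi^\pm\perp\mathbf k$ are unit vectors, and $\alpha^\pm\in C^\infty(\T)$ have zero mean.

\begin{proposition}\label{prop-plane}
Consider pairs of plane waves over the same $B_0$, with linearly independent wave vectors $\mathbf k,\mathbf k'$, and with profiles satisfying $\|\alpha^\pm\|=\|\alpha'^\pm\|$. Every compact family of such pairs is linked.
\end{proposition}

\begin{proof}
Choose axes with $B_0=b\,\ee_3$ and $\mathbf k=k\ee_1$. Apply Lemma \ref{lem-rot} with $c^\pm=\pm b$ and $A$ close to $1$ in $L^2$, and rescale by $\Lambda^{-1}$. This turns both polarizations to $\ee_3$. The same can be done at the other end. So we may assume that all waves are parallel states.

With one small jump at each end, we may also assume that the profiles come from a finite list of step functions on $n\ge4$ equal intervals, still with zero means and matching norms. By the remark on finite unions, we may treat the profiles as fixed. Lemma \ref{lem-perm}, on the grid with coordinates $(\mathbf k\cdot x,\mathbf k'\cdot x)$, changes the wave vector from $\mathbf k$ to $\mathbf k'$. It remains to change the profiles. By symmetry it is enough to change $\alpha^+$ while keeping $\alpha^-$.

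Use Lemma \ref{lem-perm} to turn both profiles into functions of $x_2$, and at the end to turn them back. Let $a_1,\dots,a_n$ be the values of $\alpha^+$ on the $n$ strips. By Lemmas \ref{lem-perm} and \ref{lem-group}, it suffices to carry out $\iota$.

Let $\sigma$ take the values $a_i-\bar a$, $i=1,2,3$, on the three thirds of $\T$. For any integer $\Lambda$, Lemma \ref{lem-perm} replaces $\alpha^+$ on the first three strips by $\bar a+\sigma(\Lambda kx_1)$. Up to an error that is arbitrarily small and independent of $\Lambda$, this is a state $Z_0$ of Lemma \ref{lem-rot}, with $\xi_0^+=\ee_3$ and no short wave in $z^-$. To see this, let $J$ consist of slightly smaller intervals inside the three strips, and smooth all jumps. If necessary, shift $c^+$ slightly on $J$, compensating in the fourth strip, so that $|c^+-c^-|$ has a lower bound on $J$ independent of $b$.

Apply Lemma \ref{lem-rot} with $\xi_1^+=-\ee_3$, and choose $\Lambda$ accordingly. This leads to $\bar a-\sigma(\Lambda kx_1)$. A last rearrangement gives three strips with the values $2\bar a-a_i$.
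\end{proof}

\section{Steering of laminates}

We return to $\T^3$ and the force $f$. We repeatedly use equidistribution. If $F$ is continuous and almost periodic and $Y$ is a submersion, then $F(\lambda Y(x)+y_0)$ tends weakly to the mean of $F$ as $\lambda\to\infty$, uniformly in $y_0$.

\subsection{Relamination}

\begin{proof}[Proof of Proposition \ref{prop-relam}]
Multiply the profiles by functions of $x$ with values in $[0,1]$, so that both laminates have the densities $\min(e^\pm,e'^\pm)$. The two jumps cost at most $2\|\sqrt e-\sqrt{e'}\|$ in the limit. The new profiles are continuous in $x$ and bounded in $C^\infty(\T)$. They vanish outside a compact set $Q\subset O\cap O'$.

For $x_0\in Q$ put $\mathbf k_0=\nabla\Phi(x_0)$ and $\mathbf k_4=\nabla\Phi'(x_0)$. Choose unit vectors
\[
\mathbf k_1\perp B(x_0),\qquad\mathbf k_2\perp B(x_0),B'(x_0),\qquad\mathbf k_3\perp B'(x_0),
\]
such that the lines spanned by consecutive $\mathbf k_j$ make angles of at least $\pi/4$. Put $\Phi_0=\Phi$, $\Phi_4=\Phi'$, and $\Phi_j=\mathbf k_j\cdot x$ for $j=1,2,3$.

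We pass from the first wave, frozen at $x_0$, to the second in four stages $\mathbf k_j\to\mathbf k_{j+1}$. The intermediate waves have profiles $\alpha^\pm(x_0,\cdot)$ and arbitrary admissible polarizations. The first two stages take place over $B(x_0)$ and the last two over $B'(x_0)$. In between, the background jumps from $z$ to $z'$, at cost $\|z-z'\|$. Fix $\ve>0$. By Proposition \ref{prop-plane}, each stage is carried out by chains within a budget of total less than $\ve$ that does not depend on $x_0$.

We now place these chains in $\T^3$. Consider stage $j$, say with background $z$, and let $T_j$ be its duration. Write the paths of the chain, laid end to end in a time variable $s$, as
\[
Z^\pm=\pm B(x_0)+\curl\Psi^\pm(s,y),
\]
with periodic potentials $\Psi^\pm$. Let $P^\pm$ be periodic pressures with $\p_sZ^\pm+Z^\mp\cdot\nabla Z^\pm+\nabla P^\pm=\E^\pm(Z)$. Near $x_0$ there is a map $Y$ with
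\[
DY(x_0)=\mathrm{Id},\qquad\mathbf k_j\cdot Y=\Phi_j,\qquad\mathbf k_{j+1}\cdot Y=\Phi_{j+1}.
\]
Choose $y_0$ with $\mathbf k_j\cdot y_0=0$ and $\mathbf k_{j+1}\cdot y_0=T_j\mathbf k_{j+1}\cdot u(x_0)$. Let $s$ be $\lambda$ times the elapsed time, and put $y=\lambda Y(x)+y_0-s\,u(x_0)$. For a cutoff $\zeta$ near $x_0$, consider the field and the pressure
\begin{equation}\label{transplant}
z^\pm(x)+\lambda^{-1}\curl\big(\zeta(x)\Psi^\pm(s,y)\big),\qquad\zeta(x)P^\pm(s,y).
\end{equation}
Where $\zeta=1$, the chain rule shows that their residual in the equation is
\[
\lambda\big(\E^\pm(Z)(s,y)+O(|x-x_0|)\big)+O(1).
\]
Where $0<\zeta<1$, it is $O(\lambda)+O(1)$. The constants depend on the chain, but only those in $O(1)$ depend on $\zeta$. At the start of the stage $\mathbf k_j\cdot y=\lambda\Phi_j$, and at its end $\mathbf k_{j+1}\cdot y=\lambda\Phi_{j+1}$. So consecutive stages match each other, and match the two laminates at the ends, up to the jumps in the budget and errors that vanish as $x\to x_0$ and $\lambda\to\infty$.

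Given $\eta>0$, each $x_0\in Q$ has a ball on which all these errors, and the terms $O(|x-x_0|)$, are below $\eta$ for large $\lambda$. Pass to a finite subcover of $Q$ and make it disjoint, up to a null set. In each piece use the perturbation \eqref{transplant}, with $\zeta$ supported in the piece and equal to $1$ outside a set of very small measure.

The pieces are disjoint and share their budgets. By equidistribution, the $L^2$ norm of the total residual is therefore at most $\lambda(\rho_i+2\eta+o(1))$ during the $i$-th path of a stage. The corresponding jump is at most $\delta_i+2\eta+o(1)$. The whole process takes a time $O(\lambda^{-1})$, so $f$ does not contribute. Its cost, apart from the jump of the background, is at most $4\ve+C_\ve\eta+o(1)$. Let $\lambda\to\infty$, then $\eta\to0$, then $\ve\to0$.
\end{proof}

\subsection{Short-time evolution}

\begin{proof}[Proof of Proposition \ref{prop-step}]
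On the concentric ball of radius $3\varrho$, write $f_B(t)=\curl\psi$ with $|\psi|\le C_f\varrho$. Let $\zeta$ be a standard cutoff in that ball, equal to $1$ on the ball of radius $2\varrho$. Then $g=f_B(t)-\curl(\zeta\psi)$ vanishes near the support of the profiles, and $\|g-f_B(t)\|\le C_f\varrho^{3/2}$.

For $0\le s\le\tau$ put $u(s)=u+\frac s2(\dot z^++\dot z^-)$, and solve the linear equations
\[
\p_sB+u(s)\cdot\nabla B-B\cdot\nabla u(s)=g,\qquad\p_s\Phi+u(s)\cdot\nabla\Phi=0 .
\]
Near the support, $B\cdot\nabla\Phi$ is transported and hence stays zero. So $z(s)=u(s)\pm B(s)$ satisfies $(\p_s+z^\pm\cdot\nabla)\Phi=0$ there. Moreover, after enlarging $C_f$,
\[
\|z(\tau)-z-\tau\dot z\|\le C_f\varrho^{3/2}\tau+O(\tau^2).
\]
Let $\xi(s)$ be the normalized projection of $\xi$ onto $\nabla\Phi(s)^\perp$, and let $\xi_\perp(s)$ complete it to an orthonormal tangential frame. At $s=0$, $\p_s\xi$ is normal. Define
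\begin{gather*}
\pi^\pm=-\xi_\perp\cdot\big(\alpha^\pm\,z^\mp\cdot\nabla\xi+\alpha^\mp\,\xi\cdot\nabla z^\pm\big)\big|_{s=0},\\
a^\pm(s)=(\alpha^\pm+s\dot\alpha^\pm)\,\xi(s)+s\,\pi^\pm\xi_\perp(s).
\end{gather*}
By \eqref{N},
\[
\E^\pm(z+W[a])=\E^\pm(z)+\P\big((\p_s+z^\mp\cdot\nabla_x)a^\pm+N^\pm\big)+O(\lambda^{-1}).
\]
We evaluate the last bracket at $s=0$. Its mean in $\vt$ is $\dv(\av{\alpha^+\alpha^-}\xi\otimes\xi)$. Its $\xi$-component is $\dot\alpha^\pm+n^\pm$, which has no oscillating part. Its $\xi_\perp$-component vanishes, by the choice of $\pi^\pm$ and because $\xi_\perp\cdot(\xi\cdot\nabla\xi)=0$. The oscillating normal part is negligible by \eqref{normal}. In view of \eqref{zdot}, the path $z+W[a]$ costs at most $C_f\varrho^{3/2}\tau+O(\tau^2)+O(\lambda^{-1})$.

At $s=\tau$, jump to the laminate with background $z(\tau)$, phase $\Phi(\tau)$, polarization $\xi(\tau)$ and profiles $\alpha^\pm+\tau\dot\alpha^\pm$. This costs $\tau\|\pi\|$ in the limit, which gives the term $\tau K$. If the profiles are proportional, then $\pi^\pm=\omega^\pm(x)\alpha^\pm$ with smooth $\omega^\pm$. In that case use the polarizations $\cos(\tau\omega^\pm)\xi+\sin(\tau\omega^\pm)\xi_\perp$ instead, and the jump costs $O(\tau^2)$. In both cases the laminate we reach has densities $e_\tau$. Proposition \ref{prop-relam} completes the proof.
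\end{proof}

\subsection{Transfer of energy}

\begin{proof}[Proof of Proposition \ref{prop-transfer}]
Join the two balls by a finite sequence of overlapping good balls, and choose laminates with the given energies supported over the overlaps. This reduces the claim to two laminates over one good ball $D$, with geodesic pairs $(\Phi_j,\xi_j)$, $j=1,2,3$.

Let $D'\Subset D$ be a ball containing the supports of $e$ and $e'$. Let $\zeta\in C_c^\infty(D)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $D'$. Since $e^\pm-e'^\pm$ has zero integral, there are $q_j^\pm\in C_c^\infty(D')$ with
\[
\dv\sum_jq_j^\pm\xi_j=e^\pm-e'^\pm .
\]
By Proposition \ref{prop-relam} we may add $\eta^2\zeta^2$ to $e$ and $e'$, at cost $O(\eta)$. Fix $\eta>0$.

Given large integers $M$ and $N$, we make $N$ rounds of three steps, each step of duration $\tau=1/(3MN)$. Step $j$ changes the current densities $E^\pm$ to $E^\pm-N^{-1}\dv(q_j^\pm\xi_j)$ and keeps the background $z$. The last step ends at $e'+\eta^2\zeta^2$. For large $N$, all these densities are at least $\eta^2/2$ on $D'$ and equal $\eta^2\zeta^2$ off $D'$. So their square roots are bounded in $C^\infty$, independently of $M$ and $N$.

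Choose $\sigma,\beta\in C_c^\infty(0,\frac12)$ with zero means, with $\av{\sigma^2}=1$, with $\beta=1$ on $\supp\sigma$, and with $\av{\beta^2}$ as small as we like. Let $\sigma',\beta'$ be their translates by $\frac12$. For step $j$ use the pair $(\Phi_j,\xi_j)$ and the profiles
\begin{gather*}
\alpha^+=A^+\sigma+v^-\beta',\qquad\alpha^-=A^-\sigma'+v^+\beta,\\
v^\pm=3Mq_j^\pm/E^\pm,\qquad A^\pm=\big(E^\pm-\av{\beta^2}(v^\mp)^2\big)^{1/2}.
\end{gather*}
Their densities are $E^\pm$, and
\[
\av{\alpha^+\alpha^-}=0,\qquad\av{(\alpha^\pm)^2\alpha^\mp}=(A^\pm)^2v^\pm=3Mq_j^\pm+O_M(\av{\beta^2})\quad\text{in }C^1 .
\]
Below, $C$ is independent of $M$ and $N$. Choose $\av{\beta^2}$ so small that the last error is at most $1$. By \eqref{edot}, on $D'$ the square roots of $e_\tau$ and of the target densities differ by at most $C\tau+O_M(\tau^2)$.

Off $D'$ we have $v^\pm=0$ and the target equals $E$. There the terms of \eqref{ndef} that are quadratic in $\alpha$ vanish, because $\alpha^\pm$ and $\hat\alpha^\pm$ live on one half of $\T$ and $\alpha^\mp$ on the other. Hence $|\sqrt{e_\tau}-\sqrt E|\le\tau\av{\dot\alpha^2}^{1/2}\le C\tau$ off $D'$.

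Since also $\|\dot z\|+K\le C$, Proposition \ref{prop-step} bounds the cost of each step by $C\tau+O_M(\tau^2)$. Summing and letting $N\to\infty$, we obtain a cost of at most $C/M$ in time $1/M$. Let $M\to\infty$, using \eqref{lsc}, and then $\eta\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm-dense}}\label{sec-dense}

Take $(\bar z,R,G^\pm)$ from Proposition \ref{prop-sub}, on the interval $[0,T+1]$. The zero set of $\bar B(t)$ is closed and has finite $\mathcal H^1$ measure. Consequently its complement is connected, and it has zero $H^1$-capacity \cite[Section 4.7]{EG}. For each $t$, choose a laminate $\LL_t$ over a good ball, with background $\bar z(t)$ and energies $G^\pm(t)$. We claim that, for every $t_0$ and $\eta>0$,
\begin{equation}\label{local}
\dd(s,\LL_s;t,\LL_t)\le\big(\|r(t_0)\|+C\eta\big)(t-s)\qquad\text{for all $s<t$ close to }t_0,
\end{equation}
where $C$ depends only on the subsolution and on $f$.

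\medskip\noindent{\bf Decomposition of the stress.}
In this paragraph everything is evaluated at $t_0$. Choose a smooth $\zeta$ with values in $[0,1]$, equal to $1$ near the zeros of $\bar B$, and so small in $H^1$ that $R'=(1-\zeta)R$ satisfies $\|R-R'\|_{H^1}<\eta$. We construct a finite decomposition
\begin{equation}\label{decomp}
R'=\sum_j\epsilon_jA_j^2\,\xi_j\otimes\xi_j,\qquad\epsilon_j=\pm1,\qquad\sum_j\|A_j\|^2=\sqrt{G^+G^-}.
\end{equation}
Here each $A_j\not\equiv0$ is smooth and supported in a good ball that has radius at most $\eta$ and carries a geodesic pair $(\Phi_j,\xi_j)$.

At $x_0\in\supp R'$, pick six unit vectors whose tensor squares form a basis of the symmetric matrices, the first three being orthonormal eigenvectors of $R'(x_0)$. Extend them to geodesic pairs. Near $x_0$ we have $R'=\sum_{i}\lambda_i\,\xi_i\otimes\xi_i$ with smooth $\lambda_i$, and $\sum|\lambda_i|=|R'|_*$ at $x_0$. For $\eta'>0$ write
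\[
\lambda_i=\tfrac12\Big(\sqrt{\lambda_i^2+\eta'^2}+\lambda_i\Big)-\tfrac12\Big(\sqrt{\lambda_i^2+\eta'^2}-\lambda_i\Big).
\]
This is a difference of squares of smooth functions. Near $x_0$, the twelve squares sum to at most $|R'|_*+7\eta'$. Multiply by a finite family $\chi_l^2$ with $\sum\chi_l^2\le1$ everywhere and $\sum\chi_l^2=1$ on $\supp R'$. For small $\eta'$, \eqref{sub2} gives \eqref{decomp} with ``$<$'' in the last relation. Adding two terms that cancel each other produces equality.

\medskip\noindent{\bf Time sharing.}
Put $\mu_j=\|A_j\|^2/\sqrt{G^+G^-}(t_0)$, so that $\sum\mu_j=1$. Let $\tau=t-s$, and divide $[s,t]$ into consecutive intervals of lengths $\mu_j\tau$. Fix $\sigma\in C^\infty(\T)$ with $\av\sigma=0$ and $\av{\sigma^2}=1$.

Suppose that at the start of the $j$-th interval we have a laminate over a good ball, with background $\tilde z$ and energies $\tilde G^\pm$. Inductively, these tend to $\bar z(t_0)$ in $C^\infty$ and to $G^\pm(t_0)$ as $s,t\to t_0$. So the geodesic pairs persist for the new magnetic field, with small changes. The finitely many balls remain good, and they remain in one component of the set where the field is nonzero. For $j=1$ this set is connected, so the ball of $\LL_s$ causes no difficulty. By Proposition \ref{prop-transfer} we pass, at no cost, to the laminate on the $j$-th geodesic pair with
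\[
\alpha^+=\sqrt{\tilde G^+}\,\frac{A_j}{\|A_j\|}\,\sigma,\qquad\alpha^-=\epsilon_j\sqrt{\tilde G^-}\,\frac{A_j}{\|A_j\|}\,\sigma .
\]
Its stress $\av{\alpha^+\alpha^-}\xi\otimes\xi$ tends to $\mu_j^{-1}\epsilon_jA_j^2\,\xi_j\otimes\xi_j$. Apply Proposition \ref{prop-step} with $K=0$. As target, take a laminate over the same ball with background $\tilde z+\mu_j\tau\dot z$ and profiles $\alpha^\pm+\mu_j\tau\dot\alpha^\pm$. This costs at most $C\eta\mu_j\tau+O(\tau^2)$.

By \eqref{zdot}, \eqref{edot} and \eqref{decomp}, the background and the energies after the last interval are
\begin{gather*}
\bar z^\pm(s)+\tau\big(f^\pm-\P\dv(\bar z^\pm\otimes\bar z^\mp+R')\big)(t_0)+o(\tau),\\
G^\pm(s)-2\tau\,(R',\nabla\bar z^\pm(t_0))+o(\tau).
\end{gather*}
The first differs from $\bar z(t)$ by at most $\tau(\|r(t_0)\|+C\eta)+o(\tau)$. By \eqref{sub2}, the second differs from $G^\pm(t)$ by at most $C\eta\tau+o(\tau)$. Recall that $G^\pm$ are bounded away from zero. Proposition \ref{prop-relam} therefore corrects the background, and rescales the profiles by constants, within the cost allowed in \eqref{local}. Proposition \ref{prop-transfer} then leads to $\LL_t$. This proves \eqref{local}.

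\medskip\noindent{\bf Conclusion.}
By compactness of $[0,T+1]$, continuity of $r$ and the triangle inequality, \eqref{local} implies
\[
\dd(0,\LL_0;T+1,\LL_{T+1})\le\int_0^{T+1}\|r\|\,dt .
\]
Moreover $\|(\LL_0)_\lambda-\bar z(0)\|^2\to G^+(0)+G^-(0)$ as $\lambda\to\infty$. By \eqref{sub1}, for large $\lambda$ there is a path on an interval containing $[0,T]$ whose cost plus initial distance to $z_0$ is less than $\ve$. A jump at time $0$ makes its initial value equal to $z_0$. \qed

\section{Proof of Theorem \ref{thm-generic}}

The deduction follows the scheme of \cite{Lions,Gal}. Let $z$ be an admissible solution with data $(z_0,f)$, and let $Z$ be a path on $[0,n]$. Test the equations with $Z$ and use the energy inequality. With $w=z-Z$, this gives
\[
\tfrac12\|w(t)\|^2\le\tfrac12\|w(0)\|^2+\int_0^t\Big((f-\E(Z),w)-\sum_\pm(w^\mp\cdot\nabla Z^\pm,w^\pm)\Big)ds .
\]
By Gronwall's inequality,
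\begin{equation}\label{stab}
\sup_{[0,n]}\|z-Z\|\le\Delta_n(Z;z_0,f):=e^{\int_0^n\|\nabla Z\|_{L^\infty}}\Big(\|z_0-Z(0)\|+\int_0^n\|f-\E(Z)\|\,dt\Big).
\end{equation}
For a Leray--Hopf solution, the additional terms are constant multiples of $\nu(\nabla u,\nabla U-\nabla u)$, where $U$ is the velocity of $Z$, and of its magnetic analogue. They are bounded above by $C_Z(\nu+\mu)$. So \eqref{stab} holds for such solutions with an extra term $C_Z\sqrt{\nu+\mu}$.

Let $\mathcal O_n$ be the set of $(z_0,f)\in\mathcal X$ such that $\Delta_n(Z;z_0,f)<1/n$ for some path $Z$ on $[0,n]$. It is open. It contains every pair with $z_0=Z(0)$ and $f=\E(Z)$ on $[0,n]$. So by Theorem \ref{thm-dense} it is dense in $\mathcal X$, and also dense in each slice $\{z_0\}\times L^1(0,\infty;\HH)$ with $z_0$ smooth. By Baire's theorem, $\mathcal G=\bigcap_n\mathcal O_n$ has the stated density properties.

Let $(z_0,f)\in\mathcal G$, and let $Z_n$ be corresponding paths. As $m\to\infty$, $Z_m(0)\to z_0$ in $\HH$ and $\E(Z_m)\to f$ in $L^1_{\rm loc}([0,\infty);\HH)$. Applying \eqref{stab} to $Z_m$ and $Z_n$ gives
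\[
\limsup_{m\to\infty}\,\sup_{[0,n]}\|Z_m-Z_n\|\le1/n .
\]
Hence $Z_m$ converges in $\HH$, locally uniformly in time. The limit $z$ is a weak solution, and it inherits the two identities in (ii). In particular it is admissible.

By \eqref{stab}, every admissible solution with data close enough to $(z_0,f)$ stays within $1/n$ of $Z_n$ on $[0,n]$. The same holds for Leray--Hopf solutions with data $(z_0,f)$ when $\nu+\mu$ is small enough. This proves (i), (iii) and the convergence in (iv). Finally, pass to the limit in the Leray--Hopf energy inequality and compare with (ii). This shows that the dissipation tends to zero. \qed

\end{document}
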